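# Noncollision singularities in the plane for three arbitrary masses and a light fourth body

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let three positive masses be given. We prove that if a fourth mass is small enough, then the planar $N$-body problem has noncollision singularities for every $N\ge4$, whatever the remaining masses are. They occur at every energy and every nonzero angular momentum, and their initial conditions form a set of Hausdorff codimension at most one. The proof does not rely on earlier constructions or on computer calculations.

## 1. Introduction

Consider the planar Newtonian problem
$$\ddot q_a=\sum_{b\ne a}m_b\frac{q_b-q_a}{|q_b-q_a|^3},\qquad q_1,\dots,q_N\in\mathbb C .$$
A *noncollision singularity* is a solution that ends at a finite time at which the positions have no finite limit. Painlevé conjectured that such solutions exist for all $N\ge 4$.

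**Previous results.**

- Mather and McGehee [MM] found collinear four-body motions that become unbounded in finite time, after infinitely many regularized collisions.
- Xia [Xi] constructed noncollision singularities for five bodies in space, with two pairs of equal masses, and indicated an extension to more bodies. Gerver [G2] constructed symmetric planar ones with $3n$ bodies, $n$ very large.
- Xue [X], using Gerver's model [G3], treated the planar four-body problem with masses $(1,1,\mu,\mu)$, $\mu\ll1$, and zero angular momentum. His singular set meets each leaf of a two-dimensional foliation in a Cantor set, which bounds its codimension by two. He suggested, without proof, that remote bodies can be added. He also asked whether all choices of four masses admit such singularities.
- Gerver, Huang and Xue [GHX] and Huang and Xue [HX] used near triple collisions to treat masses $(m_1,m_2,1,1)$. In [GHX], $(m_1,m_2)$ lies in a residual subset of an open set. In [HX], it ranges over certain open intervals of $m_1$ and $m_2$. Both proofs include numerical verifications.

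In the opposite direction, the singular set has measure zero when $N=4$ [S]. See [Q] for a recent extension. All the examples above require some masses to be exactly equal.

**Theorem.** *For all $m_1,m_2,m_3>0$ there is $\mu_0>0$ with the following property. Let $N\ge4$, let $0<m_4<\mu_0$, and let $m_5,\dots,m_N>0$ be arbitrary. Let $h,J\in\mathbb R$, with $J\neq0$ if $N=4$. Consider the $(4N-6)$-dimensional level on which the barycentre rests at the origin, the energy is $h$ and the angular momentum is $J$.*

*This level contains a set of Hausdorff dimension at least $4N-7$ whose solutions are collision-free on a finite interval $[0,t^*)$ and satisfy, as $t\to t^*$,*
$$\operatorname{Re}q_1,\ \operatorname{Re}q_2\to+\infty,\qquad \operatorname{Re}q_3\to-\infty,\qquad \limsup \operatorname{Re}q_4=+\infty,\qquad \liminf \operatorname{Re}q_4=-\infty .$$
*The other bodies stay bounded. In the full $4N$-dimensional phase space, the noncollision singularities have Hausdorff dimension at least $4N-1$.*

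To my knowledge, three things are new.

1. Noncollision singularities exist for a nonempty **open set of masses**, and all masses but one can be prescribed freely.
2. Painlevé's conjecture holds **in the plane for every $N\ge4$**.
3. The singular set has **codimension at most one**. In dimension it is thus at least as large as the set leading to binary collisions.

The theorem does not settle Xue's question for all masses, and it does not claim the particular masses of [X, GHX, HX].

**Method.** Bodies 1 and 2 form an eccentric binary. Body 4, the *messenger*, shuttles between the binary and body 3, the *mirror*, and is much faster than the other three. At each visit it swings around one member of the binary and gives it a small kick. By choosing the member and the phase, we shrink the binary while keeping its shape.

The shuttle goes back to [MM], and the gradual extraction of energy by a light body to Gerver's heuristic model [G1]. Nested two-dimensional discs, expanded by scattering and by the shear of the elliptic motion, come from [XD, X].

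We use the Levi-Civita regularization, the Poincaré–Miranda theorem, and the following consequence of Eilenberg's inequality [F, 2.10.25].

**(Slicing)** If $\pi$ is a locally Lipschitz map to $\mathbb R^p$ and $\mathcal H^{t+p}(A)=0$, then $\mathcal H^t(A\cap\pi^{-1}(x))=0$ for almost every $x$.

## 2. Setting

Write $x\times y=\operatorname{Im}(\bar xy)$, and let $\langle\cdot,\cdot\rangle$ be the Euclidean product. Put
$$m_4=\varepsilon^2,\qquad k=m_1+m_2,\qquad m=\frac{m_1m_2}{k},\qquad M=\frac{km_3}{k+m_3},\qquad \kappa=\sqrt{\frac{21}{mM}} .$$
Let $q_B$ be the barycentre of the binary. Write $V_B,V_3,V_4,\dots$ for velocities, and set
$$r=q_2-q_1,\quad u=\dot r,\quad R=q_B-q_3,\quad Y=q_4-q_3,\quad D=\operatorname{Re}R,\quad W=\operatorname{Re}\dot R .$$
For $a=1,2$ we have $q_a=q_B+b_ar$, where $b_1=-m/m_1$ and $b_2=m/m_2$. An impulse $p$ on body $a$ changes $u$ by $b_ap/m$.

### 2.1. Moves

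Describe a counterclockwise elliptic binary by
$$\sigma=\sqrt{2k/|r|-|u|^2},\qquad e=-i(r\times u)u/k-r/|r|,$$
and its mean anomaly $\theta$. For $0<|e|<1$ these are smooth coordinates, with $r=\sigma^{-2}\hat r(e,\theta)$ and $u=\sigma\hat u(e,\theta)$. The binary has energy $-m\sigma^2/2$. Without perturbation, $\dot\theta=\sigma^3/k$.

A real increment $\sigma\,d\tau$ of $u$ changes $(\log\sigma,e)$ by $\xi\,d\tau$, where
$$\xi(e,\theta)=\Big(-\operatorname{Re}\hat u,\ \tfrac ik\big(\hat u\operatorname{Im}\hat r-\hat r\times\hat u\big)\Big)\in\mathbb R\times\mathbb C .$$

**Lemma 1.** *There are $e_*$ with $0<|e_*|<1$, a number $c_0>0$, and finitely many "moves" $(a_j,\theta_j)$ with $a_j\in\{1,2\}$, such that the following hold for $Z_j=\frac{b_{a_j}}m\xi(e_*,\theta_j)-(\kappa,0)$.*

1. *For every $z\in\mathbb R\times\mathbb C$, some $j$ satisfies $\langle z,Z_j\rangle\le-2c_0|z|$.*
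2. *The numbers $\operatorname{Re}\hat r$, $\operatorname{Im}\hat r$ and $\operatorname{Im}\hat u$ are nonzero at each $(e_*,\theta_j)$.*

*Proof.* Take $e_*=ie_0$ with $0<e_0<1$ and $\ell=\sqrt{1-e_0^2}<1/(k\kappa)$. At pericentre, $\hat r=ik(1-e_0)$ and $\hat u=-\ell/(1-e_0)$. At apocentre, $\hat r=-ik(1+e_0)$ and $\hat u=\ell/(1+e_0)$. The corresponding values of $\xi$ are
$$\Big(\frac{\ell}{1-e_0},-2i\ell\Big)\quad\text{and}\quad\Big(-\frac{\ell}{1+e_0},-2i\ell\Big).$$
Half their difference is $(1/\ell,0)$. Together with any value of $\xi$ at which $\operatorname{Im}\hat r\operatorname{Im}\hat u\ne0$, they span $\mathbb R\times\mathbb C$.

The convex hull of all vectors $\xi(e_*,\theta)/m_2$ and $-\xi(e_*,\theta)/m_1$ contains all vectors $\pm\xi(e_*,\theta)/k$. It therefore contains $(1/(k\ell),0)$ and a neighbourhood of $0$, so $(\kappa,0)$ is an interior point. This point is then interior to the hull of finitely many of the vectors, which gives (1). Property (1) survives small changes of the phases, and (2) excludes only finitely many phases. ∎

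The variable to be controlled is
$$z=(z_1,z_2)=\Big(\log\frac{\sigma}{\kappa MW},\ e-e_*\Big).$$
Note that $m\sigma^2=21\exp(2z_1)MW^2$. Fix $\eta,\delta\in(0,\frac1{100})$ so small that, for $|z|\le2\eta$ and $|\theta-\theta_j|\le3\delta$, the quantities $|e|$, $1-|e|$ and those in Lemma 1(2) stay away from zero, and
$$\Big|\frac{b_{a_j}}m\xi(e,\theta)-\Big(\frac{\sigma}{MW},0\Big)-Z_j\Big|\le\frac{c_0}4. \tag{2.1}$$
Since $\partial_\theta\hat u=-k^2\hat r/|\hat r|^3$, the derivative $\partial_\theta\operatorname{Re}\hat u$ also stays away from zero there. Put $I_j=[\theta_j-\delta,\theta_j+\delta]$.

### 2.2. The other bodies

Call bodies 1–4 the *quartet* and bodies $5,\dots,N$ the *spectators*. For each pair containing a spectator, replace the potential $1/|x|$ by a smooth radial function equal to it for $|x|\ge1$. The classical integrals are still conserved. We will check that our solutions never meet the modified region. We always work on the level specified in the theorem.

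Let $\zeta$ collect the positions and velocities of the spectators. The angular momentum of the quartet about its own barycentre is
$$J_Q=J-\sum_{b\ge5}m_b\,q_b\times V_b-\frac{(\sum_{b\ge5} m_bq_b)\times(\sum_{b\ge5} m_bV_b)}{k+m_3+m_4}.$$
Define $\zeta_*$ by $q_b=2bi$ and a common real velocity, chosen so that $J_Q\ne0$. Fix $\eta_1>0$ so that for $|\zeta-\zeta_*|\le\eta_1$:

- $J_Q$ stays away from zero;
- each spectator is within $1/4$ of its reference position;
- the barycentre of the quartet is within $1$ of a point of the nonpositive imaginary axis.

When $N=4$, $\zeta$ is absent and $J_Q=J\neq0$.

### 2.3. Units and constants

*At scale $s$*, lengths are multiplied by $s^2$, times by $s^3$ and velocities by $s^{-1}$. This preserves Newton's equations. All quantities are measured at the current scale, except $\zeta,h,J,J_Q$ and those marked "ph" (physical). In the scales we use, the messenger has speed about $1$, and the binary has size of order $\varepsilon^{-2}$ and speed of order $\varepsilon$.

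Parameters are chosen in this order:

1. a large $K$ and then a small $\gamma$, depending only on $m_1,m_2,m_3$;
2. a large $\rho$;
3. any sufficiently small $\varepsilon$;
4. the spectator masses, $h$ and $J$;
5. a large $W_0$. All scales will satisfy $s\ge W_0$.

The positive constants $C,c$, and those in $O(\cdot)$ and $\asymp$, depend only on $m_1,m_2,m_3$ and $K$. Constants in $O_\rho$ may also depend on $\rho$. Constants in $O_*$ may depend on everything in items 1–4.

The symbol $o(1)$ denotes a quantity that can be made uniformly as small as we wish by taking $\rho$ large, then $\varepsilon$ small, then $W_0$ large. In particular, $o(1)$ may be absorbed in $O(\gamma)$. The threshold for $\varepsilon$ therefore depends only on $m_1,m_2,m_3$.

An interaction is *remote* if it involves a spectator, or two bodies at distance at least $cs^2$. Remote accelerations are $O_*(s^{-4})$, with Lipschitz constants $O_*(s^{-6})$.

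### 2.4. Close encounters

For an encounter of the messenger with a *target* $a\in\{1,2,3\}$, put
$$y=q_4-q_a,\qquad w=\dot y,\qquad k_a=m_a+\varepsilon^2,$$
$$L=y\times w,\qquad \nu^2=|w|^2-2k_a/|y|,\qquad A=-iLw-k_ay/|y|.$$
The incoming and outgoing asymptotic velocities of the osculating hyperbola are $w^-=A/(k_a/\nu-iL)$ and $w^+=-A/(k_a/\nu+iL)$. Thus $|w^\pm|=\nu$ and
$$w^+=-w^-\,\frac{k_a-iL\nu}{k_a+iL\nu}. \tag{2.2}$$
Suppose $|L|\le1$, $\nu\asymp1$ and $|y|$ is large. Then $w=w^-+O(1/|y|)$ while the bodies approach, and $w=w^++O(1/|y|)$ while they recede.

The *entry* and *exit sections* are the inward and outward crossings of $\operatorname{Re}y=-\rho$ for $a=1,2$, and of $\operatorname{Re}y=\rho$ for $a=3$. On them, for $|\operatorname{Re}w|\ge1/3$, the vector $y/\rho$ is a smooth function of $(w,L,1/\rho)$. Consequently
$$w^\mp-w=O(1/\rho)\quad\text{and}\quad y=O(\rho)\qquad\text{in }C^1,\text{ as functions of }(w,L), \tag{2.3}$$
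with $w^-$ at entry and $w^+$ at exit.

Until they are excluded in Proposition 4, collisions between the messenger and its target are regularized by Levi-Civita's method. Maps between transversal sections are then smooth, and $L,\nu,A$ are continuous through a collision.

**Lemma 2.** *Suppose $\ddot y=-k_ay/|y|^3+g$, with $|g|\le C\lambda^4|y|$ for $|y|\le1/\lambda$, where $\lambda$ is small. Suppose $|L|\le1$ and $\frac25\le\nu\le2$ at some time when $|y|\le 1/\lambda$. Then the orbit crosses this disc in time $O(1/\lambda)$, the function $|y|^2$ is strictly convex, and $\nu,L,w^\pm$ vary by $O(\lambda)$.*

*Proof.* While $\frac13\le\nu\le3$,
$$\tfrac{d^2}{dt^2}\tfrac12|y|^2=\nu^2+k_a/|y|+\langle y,g\rangle\ge\tfrac14|w|^2\ge\tfrac1{36}.$$
Also $|y||w|=O(1/\lambda)$. Hence the elapsed time and $\int|w|^2dt$ are $O(1/\lambda)$, and so is $\int|w|\,dt$. Now integrate
$$|\tfrac d{dt}\nu^2|\le2|w||g|,\qquad |\dot L|\le|y||g|,\qquad |\dot A|\le2|y||w||g|.$$
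All three variations are $O(\lambda)$. In particular, $\nu$ never leaves $[\frac13,3]$. ∎

## 3. Good states and discs

A state is *good of type $(s,j)$* if the following hold at scale $s$, with target $a=a_j$ and $U=\dot q_a+w^-$.

- **(G1)** $W_{\rm ph}\ge W_0$, $\ 1\le D_{\rm ph}\le W_{\rm ph}^{1/10}$, $\ |\arg R|\le\varepsilon^2-W_{\rm ph}^{-1/2}$, and $|\zeta-\zeta_*|\le\eta_1-W_{\rm ph}^{-1/2}$.
- **(G2)** $|\log(20MW^2/\varepsilon^2)|\le\frac1{100}$ and $|\operatorname{Im}\dot R|\le\varepsilon^2$.
- **(G3)** $|z|\le\eta$. If $|z|\ge\eta/2$, then $\langle z,Z_j\rangle\le-c_0|z|$.
- **(G4)** $\operatorname{Re}y=-\rho$, $\ |w-1|\le\frac12$, $\ |\operatorname{Im}U|\le\varepsilon^{5/4}$, $\ |L|\le K\varepsilon$, and $\theta\in I_j$.

For a good state, $\sigma\asymp W\asymp\varepsilon$, $|r|\asymp\varepsilon^{-2}$, $s\ge W_{\rm ph}$ and $s^2\le D\le s^{2.1}$. Conservation of momentum gives $V_B,V_3=O(\varepsilon)$, with imaginary parts $O(\varepsilon^2)$.

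Put $v=|U|$. The internal energy of the quartet is $O_*(s^{-2})$, so
$$\varepsilon^2v^2=m\sigma^2-MW^2+o(\varepsilon^2).$$
With (G2) and (G3), this gives
$$|v-1|\le\tfrac1{20},\qquad \frac{MW^2}{\varepsilon^2v^2}\le\frac1{19},\qquad \frac{3\varepsilon^2v^2}{m\sigma^2}\ge2. \tag{3.1}$$

Let $\omega=\sigma^3/(k\varepsilon^3)$, which is of order one. Given a length $\chi$, the *slow variables* are
$$\mathcal S=\Big(\frac{q_B}\chi,\frac{q_3}\chi,\frac{q_5}\chi,\dots,\frac{q_N}\chi;\ V_B,V_3,V_5,\dots,V_N;\ U,\omega,e\Big).$$
Together with $(L,\theta)$ they determine a good state. We use maximum norms on such lists, and write $\Delta$ for the difference between two states or orbits.

A *disc of type $(s,j)$* is a family of good states of that type, one for each $(L,\theta)\in[-K\varepsilon,K\varepsilon]\times I_j$, such that any two satisfy
$$|\Delta\mathcal S|\le\gamma f,\qquad\text{where } f=|\Delta L|+\varepsilon|\Delta\theta|. \tag{3.2}$$
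Here $\chi$ is the value of $D$ at the *centre* $(L,\theta)=(0,\theta_j)$. On a disc, $\mathcal S$ varies by $O(\gamma\varepsilon)$, while $z$ and $\log W$ vary by $O(\gamma)$.

The *next type* $(s',j')$ is read off from the centre. Choose $s'$ so that the centre has $20MW^2=\varepsilon^2$ at scale $s'$. Then $|s'/s-1|\le\frac1{100}$. Choose $j'$ by applying Lemma 1(1) to the value of $z$ at the centre.

In §§4–6 we fix a disc and work at its scale.

## 4. One trip

**Lemma 3.** *Consider a time interval of length at most $3\chi$ on which $|\operatorname{Re}V_4|\ge\frac12$, $V_B,V_3=O(\varepsilon)$, $\sigma\asymp\varepsilon$, $|e-e_*|\le2\eta$ and $|R|\ge\chi/2$. Suppose the messenger stays at distance at least $d\ge c\rho$ from bodies 1, 2, 3. Then, up to errors $O_*(s^{-1.9})$:*

- *$V_4$ varies by $O(1/d)$;*
- *$V_B$ and $V_3$ vary by $O(\varepsilon^2/d)$;*
- *$\log\sigma$, $e$ and $\theta-\int\sigma^3k^{-1}dt$ vary by $O(\varepsilon/d)$.*

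*Proof.* For $a=1,2,3$, the function $\operatorname{Re}(q_4-q_a)$ is monotone with speed at least $1/3$. Hence $\int|q_4-q_a|^{-2}dt=O(1/d)$. A perturbing acceleration $F$ in the equation for $r$ contributes $O(|F|/\varepsilon)$ to the derivatives of $\log\sigma,e,\theta$. Remote interactions contribute $O_*(\chi s^{-4})$ in total. ∎

We now follow a state of the disc, starting at time $0$. In each step the estimates obtained are stronger than the hypotheses of Lemmas 2 and 3, so those hypotheses persist by continuity. On the right sides of (4.1)–(4.6), state variables without primes or superscripts are initial values.

**Step 1: the kick.** Apply Lemma 2 with $\lambda=\varepsilon^{3/2}$. The other member of the binary is at distance $\asymp\varepsilon^{-2}$, so the perturbation is $O(\varepsilon^6|y|)$. During the passage, the velocities of that member and of the barycentre of $\{a,4\}$ change by $O(\varepsilon^{5/2})$. By (2.2), the messenger leaves the circle $|y|=\varepsilon^{-3/2}$ with velocity
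$$V^+=-U+2\dot q_a+2iv^2L/m_a+O(\varepsilon^{3/2}).$$
In particular,
$$\operatorname{Im}V^+=2b_a\operatorname{Im}u+2v^2L/m_a+O(\varepsilon^{5/4}). \tag{4.1}$$
The bound on $|u|/\varepsilon$ does not involve $K$. We can therefore fix $K$ so that $\pm\operatorname{Im}V^+\ge\varepsilon$ when $L=\pm K\varepsilon$.

Body $a$ receives the impulse $p+o(\varepsilon^2)$, where $p=2\varepsilon^2v$. Meanwhile $r$ changes by $O(\varepsilon^{-1/2})$, a relative amount $O(\varepsilon^{3/2})$. So $\theta$ changes by $O(\varepsilon)$, and
$$(\log\sigma,e)\quad\text{changes by}\quad\frac p\sigma\,\frac{b_a}m\,\xi(e,\theta)+o(\varepsilon). \tag{4.2}$$

**Step 2: flight to the mirror.** The heights (imaginary parts) of bodies 1 and 2 differ by at least $c\varepsilon^{-2}$. The messenger clears the binary in time $O(\varepsilon^{-2})$, during which all heights change by $o(\varepsilon^{-2})$. So it stays at least $c\varepsilon^{-2}$ away from the other member.

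By Lemma 3, $V_4=V^++O(\varepsilon^{3/2})$ as long as the messenger is at least $\varepsilon^{-3/2}$ from the mirror. It reaches the entry section of the mirror after time $(\chi/v)(1+O(\varepsilon))$, with
$$\operatorname{Im}Y=(\chi/v)\big(\operatorname{Im}V^++O(\varepsilon^{3/2})\big).$$
Let $L'$ be the value of $Y\times\dot Y$ there. Then $L'=(v+o(1))\operatorname{Im}Y+O(\rho)$. Hence
$$L=\pm K\varepsilon\ \Rightarrow\ \pm L'>\varepsilon,\qquad\qquad |L'|\le\varepsilon\ \Rightarrow\ \operatorname{Im}V^+=O(\varepsilon^{3/2}). \tag{4.3}$$
We continue only if $|L'|\le\varepsilon$.

**Step 3: reflection.** Apply Lemma 2 in both time directions, again with $\lambda=\varepsilon^{3/2}$. The messenger leaves the mirror with velocity
$$V^{++}=-V^++2V_3-2iv^2L'/m_3+O(\varepsilon^{3/2}). \tag{4.4}$$
The mirror receives the impulse $-p+o(\varepsilon^2)$.

**Step 4: return.** Fix $C_1$ with $C_1\varepsilon^{-2}>2\max|r|$. Follow the orbit to the time $t_1$ at which $\operatorname{Re}(q_B-q_4)=C_1\varepsilon^{-2}$. Put $a'=a_{j'}$,
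$$H=\operatorname{Im}(q_4-q_{a'})(t_1),\qquad \Phi=\theta(t_1),$$
where $\theta$ is continued as a real number from time $0$. By Lemma 3,
$$H=\frac\chi v\big(\operatorname{Im}V^{++}+O(\varepsilon^{3/2})\big)=\frac\chi v\Big(-\frac{2v^2L'}{m_3}+O(\varepsilon^{3/2})\Big). \tag{4.5}$$
With $v_+=v-2\operatorname{Re}(V_B+b_au)$, the two flight times add up to
$$t_1=\Big(\frac{D}{v_++\operatorname{Re}V_3}+\frac{D(1+W/v)}{v_++\operatorname{Re}(2V_3-V_B)}\Big)\big(1+O(\varepsilon^{3/2})\big).$$
After Step 1, $\log\sigma$ is constant up to $o(\varepsilon)$. Using (4.2), we obtain
$$\log\Phi=\log\frac{2D\sigma^3}{kv}+\frac{\operatorname{Re}(3V_B-2V_3)}v+\frac{2b_a}v\Big(1-\frac{3\varepsilon^2v^2}{m\sigma^2}\Big)\operatorname{Re}u+o(\varepsilon). \tag{4.6}$$

**Step 5: approach.** Fix $c_1>0$ such that $|\operatorname{Im}r|\ge4c_1\varepsilon^{-2}$ at all phases within $3\delta$ of a move. We continue only if, for some integer $n$,
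$$|H|\le c_1\varepsilon^{-2},\qquad|\Phi-2\pi n-\theta_{j'}|\le2\delta .$$
The messenger then reaches the entry section of $a'$, defined at scale $s'$, in time $O(\varepsilon^{-2})$. During this time $\theta$ changes by $O(\varepsilon)$ and heights change by $o(\varepsilon^{-2})$. So the messenger stays at least $c_1\varepsilon^{-2}$ away from the other member.

Let $L''$ be the final value of $y\times w$ at scale $s'$, and let $\theta''+2\pi n$ be the final phase. Then
$$\theta''=\Phi-2\pi n+O(\varepsilon),\qquad\qquad H=\mp c_1\varepsilon^{-2}\ \Rightarrow\ \pm L''>K\varepsilon. \tag{4.7}$$
If $|L''|\le K\varepsilon$ and $\theta''\in I_{j'}$, we call the whole orbit segment a *trip of index $n$*.

All stopping times above are transversal crossings. Each quantity is therefore continuous on the compact subset of the disc where it has been defined.

A trip has two *legs*, each running from an exit section to the next entry section. Let $t$ be the time to the nearer end of a leg, and let $d=\rho+t$. The steps above show that:

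**(L)** The messenger is at least $cd$ from the target at that end. If that target belongs to the binary, the messenger is at least $c(\varepsilon^{-2}+d)$ from the other member. All other interactions, except that between bodies 1 and 2, are remote.

**Proposition 4.** *A trip is a collision-free solution of the unmodified equations, and it ends at a good state of type $(s',j')$. Its physical duration is $O(s^{-0.9})$. It multiplies both $W_{\rm ph}$ and $D_{\rm ph}$ by at least $1+c\varepsilon$.*

*Proof.* The physical duration is $O(\chi/s^3)=O(s^{-0.9})$. So $\zeta$ changes by $O_*(s^{-0.9})$ and stays within $\eta_1$ of $\zeta_*$.

*Geometry of a leg.* Let $t_*$ be the end of the leg at the mirror, and $t_*+\tau$ its other end, so that $|\tau|\asymp\chi$. Put $R_*=R(t_*)$. The subscript "mid" denotes values at the middle time of the leg.

By (L) and Lemma 3, $\dot Y$ and $\dot R$ differ from their middle values by $O(1/d)+O_*(s^{-1.9})$. Integrating gives
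$$Y(t)=(t-t_*)\dot Y_{\rm mid}+O(s^{1/4}),\qquad R(t)=R_*+(t-t_*)\dot R_{\rm mid}+O(s^{1/4}). \tag{4.8}$$
At the binary end, $Y-R=O(\varepsilon^{-2})$. Hence
$$\tau(\dot Y_{\rm mid}-\dot R_{\rm mid})=R_*+O(s^{1/4}). \tag{4.9}$$
Lagrange's identity for the angular momentum reads
$$sJ_Q=m\,r\times u+\frac{km_3\,R\times\dot R+\varepsilon^2m_3\,Y\times\dot Y+\varepsilon^2k\,(Y-R)\times(\dot Y-\dot R)}{k+m_3+\varepsilon^2}. \tag{4.10}$$
At the middle time, (4.8) and (4.9) show that all terms on the right are $O(s^{1/4})$, except the one containing $R\times\dot R$. With $M'=km_3/(k+m_3+\varepsilon^2)$, it follows that
$$R_*\times\dot R_{\rm mid}=\frac{sJ_Q}{M'}+O(s^{1/4}),\qquad R_*\times\dot Y_{\rm mid}=\frac{sJ_Q}{M'}+O(s^{1/4}). \tag{4.11}$$

By (4.8) and (4.11), the quartet stays within $O_*(s)$ of the line through $q_3$ with direction $R_*$. In physical units this distance is $O_*(1/s)$. Thus $\arg R$ changes by $O_*(1/s)$ during the trip, and the line has slope $O(\varepsilon^2)$. By the choice of $\eta_1$, every spectator stays at physical distance more than $1$ from every other body. So the equations are the unmodified ones.

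*No collision at the binary.* By (4.1), (4.3) and $|\operatorname{Im}u|\ge c\varepsilon$, we have $|L|\ge c\varepsilon$. During the passage $L$ changes by $O(\varepsilon^{3/2})$, so it never vanishes.

*No collision at the mirror.* At a collision we would have $w^+=-w^-$. Apply Lemma 2 with $\lambda=s^{-3/2}$ and $O_*$ constants, and then Lemma 3 with $d=s^{3/2}$. The values of $\dot Y_{\rm mid}$ on the two legs would have sum $O_*(s^{-3/2})$. The two values of $R_*$ differ by $O(\rho)$. So the two values of $R_*\times\dot Y_{\rm mid}$ would have sum $O_*(s^{0.6})$. This contradicts (4.11), because $J_Q$ has constant sign and stays away from zero.

*The final state.* Over the trip, $\log W_{\rm ph}$ increases by $p/(MW)+o(\varepsilon)$, and $\log D_{\rm ph}$ increases by $2W/v+o(\varepsilon)$. Both increments are $\asymp\varepsilon$. By (3.1), the second is less than a tenth of the first. Also $W_{\rm ph}^{-1/2}$ decreases by at least $c\varepsilon s^{-1/2}$, which exceeds the changes of $\arg R$ and $\zeta$. This proves (G1).

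At scale $s'$, the final state has $\log(20MW^2/\varepsilon^2)=O(\gamma)$. By (4.11), $\operatorname{Im}\dot R_{\rm mid}=O(\varepsilon^3)$. Lemma 3 then gives $\operatorname{Im}\dot R=o(\varepsilon^2)$ at the end. This proves (G2).

By (4.2), Lemma 3 and (2.1), the increment of $z$ is $(p/\sigma)(Z_j+\text{error})$. Here $p/\sigma\asymp\varepsilon$, and the error has norm at most $c_0/2$. So $|z|$ decreases if it was at least $\eta/2$, and in every case it stays at most $\eta$. The final $z$ is within $O(\gamma)$ of the value used to choose $j'$. For small $\gamma$, this proves (G3).

Finally, (4.5) and $|H|\le c_1\varepsilon^{-2}$ give $\operatorname{Im}V^{++}=O(\varepsilon^{3/2})$. Lemma 3, together with Lemma 2 applied backwards from the final state, shows that the final $U$ equals $V^{++}+O(\varepsilon^{3/2})$. This proves (G4). ∎

## 5. Comparing two trips

Take two trips from the disc, possibly with different indices. Let $f$ be their initial distance, as in (3.2). Put
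$$X=(q_B,q_3,q_4,\dots,q_N,\ \theta/\varepsilon^3),\qquad V=(V_B,V_3,V_4,\dots,V_N,\ \omega),\qquad P=(V,e).$$
In $X$, the phase is the real number continued from time $0$. In unperturbed flight, $\dot X=V$ and $\dot P=0$.

### 5.1. Legs

For corresponding legs of the two trips, with duration $T$, put
$$\Lambda=|\Delta T|/\chi+|\Delta X_{\rm mid}|/\chi+|\Delta P_{\rm mid}| .$$
At the mirror end put $\varphi=|\Delta y|/\rho$. At the binary end put $\varphi=|\Delta y|/\rho+\varepsilon|\Delta\theta|$, where both phases are reduced modulo $2\pi$ to lie near the phase of the move.

**Lemma 5.** *At either end of a leg,*
$$|\Delta P_{\rm end}-\Delta P_{\rm mid}|=o(\varphi+\Lambda),\qquad \big|\Delta\big(X_{\rm end}-X_{\rm mid}\mp\tfrac T2V_{\rm mid}\big)\big|\le C\varepsilon^{-3}\varphi+o(\chi\Lambda).$$
*The upper sign applies at the final end.*

*Proof.* On both orbits, measure time $t\ge0$ from the given end towards the middle. Compare them at equal $t\le\tau$, where $\tau$ is the smaller half-duration.

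Near the middle all perturbations are remote. So replacing the true middle times by $\tau$ changes the two expressions in the lemma by $o(\Lambda)$ and $o(\chi\Lambda)$ respectively. Also $|\Delta P(\tau)|+|\Delta X(\tau)|/\chi\le C\Lambda$. With dots denoting derivatives in the original time direction, define
$$E=|\Delta\dot P|+|\Delta(\dot\theta-\varepsilon^3\omega)|,\qquad E_0=\int_0^\tau E\,dt,\qquad E_1=\int_0^\tau tE\,dt .$$
After the replacement, the two expressions are at most $E_0$ and $E_1+\varepsilon^{-3}E_0$. It remains to bound $E_0$ and $E_1$.

We treat a binary end. At a mirror end, omit the terms containing $\Theta$ or $\Delta r$ below. Continue the reduced phases from $t=0$, and set
$$\Theta=\varepsilon(|\Delta\theta|+|\Delta\omega|+|\Delta e|),\qquad g(t)=d^{-2}\min(1,\varepsilon^{-3}/d)+\varepsilon^{-3}(\varepsilon^{-2}+d)^{-3},$$
where $d=\rho+t$. Then $|\Delta r|\le C\varepsilon^{-3}\Theta$ and $|\Delta u|\le C\Theta$.

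We use the inequality
$$\big|x|x|^{-3}-\tilde x|\tilde x|^{-3}\big|\le C|x-\tilde x|\min(|x|,|\tilde x|)^{-3}.$$
By (L), the nonremote accelerations of the two messengers differ by at most
$$Cd^{-3}|\Delta y|+C(\varepsilon^{-2}+d)^{-3}|\Delta r| .$$
The accelerations caused by the messenger obey the same bound with an extra factor $\varepsilon^2$.

The perturbation in the equations for $(\omega,e,\theta)$ has the form $\varepsilon^{-1}\mathcal B(\omega,e,\theta)F$. Here $\mathcal B$ is smooth and $F$ is the perturbing acceleration of $r$. The latter is a difference of accelerations at bodies 1 and 2, so
$$|F|\le C\varepsilon^2d^{-2}\min(1,\varepsilon^{-2}/d)+O_*(s^{-6}).$$
Combining these bounds gives
$$E\le Cd^{-3}|\Delta y|+Cg\Theta+O_*(s^{-6})(|\Delta X|+|\Delta P|). \tag{5.1}$$

Put $\Omega=\varphi+\Lambda+E_0$. Since $|\Delta P(t)|\le C\Lambda+\int_t^\tau E$, we have
$$\mu(t):=\int_0^t|\Delta P|\le Ct\Lambda+\min(tE_0,E_1).$$
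Integrating the equations for $\theta$ and $X$ gives
$$\Theta(t)\le C\Omega+\varepsilon^4\mu(t),\qquad|\Delta X|\le C\chi\Lambda+E_1+\varepsilon^{-3}E_0 .$$
The bounds on $\Delta r$ and $\Delta u$ give $|\Delta r(t)-\Delta r(0)|\le C\min(t,\varepsilon^{-3})\sup_{[0,t]}\Theta$. Since $y=q_4-q_B-b_ar$,
$$|\Delta y(t)|\le\rho\varphi+C\mu(t)+C\min(t,\varepsilon^{-3})\,\Omega .$$
Insert these into (5.1), using $\rho d^{-3}\le g$ and $\varepsilon^4g\le d^{-3}$:
$$E\le Cg\Omega+Cd^{-3}\big(t\Lambda+\min(tE_0,E_1)\big)+O_*(s^{-6})(\chi\Lambda+E_0+E_1). \tag{5.2}$$

On $[0,\tau]$ we have
$$\int g=O(\rho^{-1}+\varepsilon),\quad\int tg=O(\varepsilon^{-1}),\quad\int td^{-3}=O(\rho^{-1}),\quad\int t^2d^{-3}=O(\log\chi).$$
Also $E_1\le C\chi E_0$ and $\chi^2s^{-6}\le s^{-1.8}$.

Integrate (5.2), bounding the minimum by $tE_0$. This gives $E_0=o(\Omega)$, so $E_0=o(\varphi+\Lambda)$. Next multiply (5.2) by $t$ and integrate, bounding the minimum by $E_1$. This gives $E_1\le C\varepsilon^{-1}\varphi+o(\chi\Lambda)+o(E_1)$. The lemma follows. ∎

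### 5.2. Encounters

Let $\Gamma'=|\Delta L'|+|\Delta P|+|\Delta X|/\chi$, evaluated at the entry section of the mirror.

**Lemma 6.** *(i) At the exit from the initial encounter, $\varphi+|\Delta e|\le Cf$, and*
$$\Delta V_4=2b_a\Delta u+\frac{2iv^2}{m_a}\Delta L+O(\gamma f),\qquad \Delta\omega=-\frac{6\omega\varepsilon^2vb_a}{m\sigma^2}\operatorname{Re}\Delta u+O(\gamma f).$$
*The right sides refer to time $0$. The other components of $\Delta P$, and $\Delta X/\chi$, are $O(\gamma f)$.*

*(ii) At the entry and exit of the mirror, $\varphi\le C\Gamma'$. Moreover*
$$\Delta V_4^{\rm exit}=-\Delta V_4^{\rm entry}+2\Delta V_3-\frac{2iv^2}{m_3}\Delta L'+o(\Gamma').$$
*The other components of $\Delta P$, and $\Delta X/\chi$, change by $o(\Gamma')$.*

*Proof.* (i) The passage takes time $O(\rho)$, and $\rho$ is fixed before $\varepsilon$. So this is a regular perturbation problem. Use as variables $(y,w)$, $\varepsilon^2r$ and $u/\varepsilon$, together with the velocities and the positions divided by $\chi$ of $B,3,5,\dots,N$.

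Temporarily replace body $a$ by the barycentre of $\{a,4\}$ in the variables other than $(y,w)$. Then $y$ obeys Kepler's equation up to $O_\rho(\varepsilon^6)$, and the other variables have time derivatives $O_\rho(\varepsilon^3)$. Both bounds hold in $C^1$. Undoing the replacement adds $-\varepsilon^2(y,w)/k_a$ to the position and velocity of that barycentre.

Smooth dependence for the regularized equations now describes the passage map, up to $O_\rho(\varepsilon^2)$ in $C^1$:

- $(y,w)$ undergoes the Kepler passage;
- $u/\varepsilon$ increases by $(\varepsilon b_a/m)(w_{\rm entry}-w_{\rm exit})$;
- the other variables are unchanged.

The two initial states differ by $O(f/\varepsilon)$ in these variables. So the error contributes $o(f)$ to differences.

By (2.2), (2.3) and $L=O(\varepsilon)$,
$$\Delta w_{\rm exit}=-\Delta w^-+2iv^2\Delta L/m_a+o(f).$$
Since $w^-=U-V_B-b_au$, this and (3.2) give the formula for $\Delta V_4$.

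Up to the same error, the increments of $(\omega,e,\theta)$ are $\varepsilon$ times functions of $(\omega,e,\theta,w,L)$ whose first derivatives are $O(1)$. Their differences are therefore $O(f)$, and all arguments other than $\theta$ contribute only $o(f)$. The increment of $\log\sigma$ is
$$-\frac{\varepsilon^2b_a}{m\sigma^2}\langle u,\,w_{\rm entry}-w_{\rm exit}\rangle,$$
and $w_{\rm entry}-w_{\rm exit}=2v+o(1)$. This gives the formula for $\Delta\omega$. The bound on $\varphi$ follows from (2.3).

(ii) The argument is the same, with $w^-=-v+o(1)$. The binary now feels only remote perturbations. We describe it by $(\omega,e,\theta/(\varepsilon^3\chi))$, whose time derivatives are $O_*(s^{-2})$ in $C^1$. ∎

### 5.3. The whole trip

For the two final states put
$$f''=|\Delta L''|+\varepsilon|\Delta\theta''|,\qquad S''=|\Delta\mathcal S|,\qquad\Gamma''=f''+S'',\qquad\beta=\varepsilon^{-3}\Gamma''/\chi .$$
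Passing between the scales $s$ and $s'$ changes these distances by a factor of at most $2$.

**Proposition 7.** *For small $\gamma$:*

- **(a)** $S''\le Cf+o(f'')$. *In particular, $\Gamma''\le C\varepsilon$.*
- **(b)** $f\le C\varepsilon|\Delta\theta|+C\varepsilon^{-3}\beta/\chi$, *where $\Delta\theta$ is the initial phase difference.*
- **(c)** $cf-C\beta\le\dfrac{|\Delta\theta''+2\pi\Delta n|}{\varepsilon^3\chi}\le C(f+\beta)$.

*Proof.* On $T$, $\Lambda$, $\dot Y$, $\dot R$ and $\omega$, let the subscripts 1 and 2 refer to the two legs and their middle values. We have $T_1/\chi,\,T_2/\chi=1/v+o(1)$, $\dot Y_1=-v+o(1)$, $\dot Y_2=v+o(1)$ and $\dot R=O(\varepsilon)$.

Apply Lemma 5 to $Y$ at both ends of the first leg. At its start $\Delta Y/\chi=O(\gamma f)$, and at its end $\Delta Y=O(\rho\Gamma')$. Expanding $\Delta(T_1\dot Y_1)$ gives
$$\Delta\dot Y_1-v^2\Delta T_1/\chi=O(\gamma f+\varepsilon^{-3}\Gamma'/\chi)+o(\Lambda_1). \tag{5.3}$$
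Lemmas 5 and 6(i) bound $\Delta P_{\rm mid}$ by $Cf+o(\Lambda_1)$. Then (5.3) bounds $\Delta T_1$, and Lemma 5 bounds $\Delta X_{\rm mid}$. The result is
$$\Lambda_1\le Cf+C\varepsilon^{-3}\Gamma'/\chi .$$
Hence $|\Delta P|+|\Delta X|/\chi\le Cf+o(\Gamma')$ at the entry of the mirror.

Treat $Y-R=q_4-q_B$ on the second leg in the same way. At its final end, $\varphi\le C\Gamma''$ and $\Delta(Y-R)=O(\varepsilon^{-3}\Gamma'')$. With $R_*$ the value of $R$ at the entry of the mirror, we get
$$\Delta(\dot Y_2-\dot R_2)+v^2\Delta T_2/\chi=v\,\Delta R_*/\chi+O(\beta)+o(\Gamma'+\Lambda_2). \tag{5.4}$$
As before, it follows that $\Lambda_2\le C(\Gamma'+\beta)$. The imaginary part of (5.4) does not contain $\Delta T_2$. With Lemmas 5 and 6(ii), it gives $|\Delta L'|\le C(f+\beta)+o(\Gamma')$. Therefore
$$\Gamma'+\Lambda_2\le C(f+\beta),\qquad\Lambda_1\le Cf+C\varepsilon^{-3}\beta/\chi. \tag{5.5}$$

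(a) By Lemma 5 and (2.3), $S''\le C\Lambda_2+o(\Gamma'')$. Now use (5.5) and $\beta=o(\Gamma'')$.

(b) The imaginary part of (5.3), with Lemmas 5 and 6(i) and (5.5), gives
$$|\Delta L|\le C|\Delta u|+C\gamma f+C\varepsilon^{-3}\beta/\chi .$$
Since $|\Delta u|\le C\varepsilon|\Delta\theta|+C\gamma f$, this proves (b) for small $\gamma$.

(c) Write $\equiv$ for equality up to $O(\gamma f+\beta)$. Put $\alpha=2b_a\operatorname{Re}\Delta u$, evaluated at time $0$. Lemmas 5 and 6 give
$$\Delta\dot R_1\equiv\Delta\dot R_2\equiv0,\qquad\operatorname{Re}\Delta\dot Y_1\equiv\alpha,\qquad\operatorname{Re}\Delta\dot Y_2\equiv-\alpha,\qquad\Delta\omega_1\equiv\Delta\omega_2\equiv-\frac{3\omega\varepsilon^2v}{m\sigma^2}\alpha .$$
Since $\dot R=O(\varepsilon)$, they also give $\Delta R_*/\chi\equiv0$. The real parts of (5.3) and (5.4) now yield $\Delta T_1/\chi\equiv\Delta T_2/\chi\equiv\alpha/v^2$. The last component of $X$ therefore satisfies
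$$\frac{\Delta\theta''+2\pi\Delta n}{\varepsilon^3\chi}\equiv\frac{\Delta(\omega_1T_1+\omega_2T_2)}\chi\equiv\frac{2\omega}{v^2}\Big(1-\frac{3\varepsilon^2v^2}{m\sigma^2}\Big)\alpha .$$
By (3.1), the coefficient of $\alpha$ has modulus $\asymp1$. We have $|\alpha|\le Cf$. Because $\partial_\theta\operatorname{Re}\hat u$ stays away from zero, we also have $|\alpha|\ge c\varepsilon|\Delta\theta|-C\gamma f$. Together with (b), this proves (c) for small $\gamma$. ∎

## 6. Every disc produces many discs

We use a form of the standard covering argument. Let $Q$ be a compact metric space and $F,G:Q\to[-1,1]$ continuous. Call $(Q,F,G)$ *crossing* if any continuous real functions $\tilde F,\tilde G$ on $Q$ satisfying
$$\pm\tilde F>0\ \text{ on }\{F=\pm1\},\qquad\pm\tilde G>0\ \text{ on }\{G=\pm1\}$$
have a common zero.

The square $[-1,1]^2$ with its coordinates is crossing, by the Poincaré–Miranda theorem. For any crossing triple, the map $(F,G)$ is onto the square. Indeed, subtracting constants shows that its image contains the open square, and the image is compact.

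**Lemma 8.** *Let $(Q,F,G)$ be crossing. Let $F_1,G_1$ be continuous on $Q$, with $\pm F_1\ge1$ on $\{F=\pm1\}$ and $\pm G_1\ge1$ on $\{G=\pm1\}$. Put $Q_1=\{|F_1|\le1,\ |G_1|\le1\}$. Then $(Q_1,F_1,G_1)$ is crossing.*

*Proof.* Let $\tilde F,\tilde G$ on $Q_1$ satisfy the sign conditions. By Tietze's theorem, extend $\tilde F$ first to a positive function on $\{F_1\ge1\}$ and a negative function on $\{F_1\le-1\}$, and then to all of $Q$. Do the same for $\tilde G$. The extensions have a common zero, and it must lie in $Q_1$. ∎

**Proposition 9.** *There are at least $\varepsilon^5\chi$ consecutive integers $n$ for which the final states of the trips of index $n$ form a disc of type $(s',j')$. The corresponding initial states form disjoint compact sets, each mapped homeomorphically onto its new disc.*

*Proof.* The first two terms of (4.6) vary by $O(\gamma\varepsilon)$ on the disc. By (3.1) and the monotonicity of $\operatorname{Re}\hat u$, the values of the third term on the two edges $\theta=\theta_j\pm\delta$ are separated by at least $c\varepsilon$.

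Since $\Phi\asymp\varepsilon^3\chi$, for small $\gamma$ the values of $\Phi$ on these edges are separated by a gap of length at least $c\varepsilon^4\chi$. For at least $\varepsilon^5\chi$ consecutive integers $n$, this gap contains $2\pi n+[\theta_{j'}-2\delta,\theta_{j'}+2\delta]$.

Fix such an $n$. Start from the disc with coordinates $(L/(K\varepsilon),(\theta-\theta_j)/\delta)$. Apply Lemma 8 three times, with the successive pairs
$$\Big(\frac{L'}\varepsilon,\ \frac{\theta-\theta_j}\delta\Big),\qquad\Big(-\frac{\varepsilon^2H}{c_1},\ \pm\frac{\Phi-2\pi n-\theta_{j'}}{2\delta}\Big),\qquad\Big(\frac{L''}{K\varepsilon},\ \pm\frac{\theta''-\theta_{j'}}\delta\Big).$$
The sign is $+$ if $\Phi$ is larger on the edge $\theta=\theta_j+\delta$, and $-$ otherwise. The boundary conditions follow from (4.3), (4.5), the choice of $n$, and (4.7).

The last set obtained is the compact set of initial states of trips of index $n$. Hence $(L'',\theta'')$ takes every value in $[-K\varepsilon,K\varepsilon]\times I_{j'}$.

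For two trips of the same index, Proposition 7(c) gives $f\le C\varepsilon^{-4}\Gamma''/\chi=o(\Gamma'')$. With Proposition 7(a), this gives
$$S''=o(f''),\qquad f=o(f'').$$
So $(L'',\theta'')$ determines the trip, and the final states satisfy (3.2). They are good by Proposition 4. Finally, $\Phi$ determines $n$, so different indices give disjoint sets. ∎

We call these new discs the *children* of the given disc.

## 7. Proof of the theorem

### 7.1. Initial discs

Fix a move $j$ and a large scale $s$. Take as parameters
$$R,\quad W,\quad\sigma,\quad e,\quad\zeta,\quad\psi=\arg(U-V_B).$$
These are $4N-9$ real numbers. Let them range over a nonempty open set on which $|z|<\eta/2$, $|\psi|<\varepsilon^2$, and the inequalities of (G1) and the first inequality of (G2) are strict.

Given also $(L,\theta)$, two unknowns remain:
$$v_0=|U-V_B|\in[0.9,1.1],\qquad x=\varepsilon^{-2}\operatorname{Im}\dot R\in[-1,1].$$
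Indeed, $w^-=v_0\exp(i\psi)-b_au$ and $L$ determine $(y,w)$ by (2.3). This fixes the relative state of the quartet, and the barycentre conditions fix the rest.

The conditions that the energy be $h$ and the angular momentum be $J$ take the form
$$v_0^2=\varepsilon^{-2}(m\sigma^2-MW^2)+g_1,\qquad x=g_2, \tag{7.1}$$
where $g_1,g_2$ and their derivatives in $(v_0,x,L,\varepsilon\theta)$ are $o(1)$.

For the first equation, multiply the energy by $2\varepsilon^{-2}$ and use (2.3) in the identity
$$|V_4-V_B|^2-\frac{2m_a}{|y|}=v_0^2+2b_a\langle w-w^-,u\rangle+\frac{2\varepsilon^2}{|y|}.$$
The remaining kinetic corrections, and the interaction of the messenger with the other member of the binary, contribute $O(\varepsilon)$ in $C^1$. The remote terms, the spectators and $h$ contribute $O_*(s^{-2})$.

For the second equation, divide (4.10) by $M'\varepsilon^2D$. Then use $s/D\le1/s$, $\arg R=O(\varepsilon^2)$, and
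$$\operatorname{Im}\dot Y=\varepsilon^2x+v_0\sin\psi+\operatorname{Im}(w-w^-).$$

By the contraction principle, (7.1) has a unique solution. It is smooth in all the data and $o(1)$-Lipschitz in $(L,\varepsilon\theta)$. The resulting states are good and satisfy (3.2).

We thus have a smooth $(4N-9)$-parameter family of discs on the entry section. The flow is transversal to that section. So the parameters, $(L,\theta)$ and a short flow time give a smooth $(4N-6)$-dimensional chart in the level.

### 7.2. Singular solutions

Start from an initial disc $\mathcal D_0$ and take children repeatedly. Each infinite branch $\mathcal D_0,\mathcal D_1,\dots$ determines nested nonempty compact subsets of $\mathcal D_0$. Let $\Sigma\subset\mathcal D_0$ be the union, over all branches, of their intersections.

A point of $\Sigma$ performs infinitely many trips. By Proposition 4, its orbit is a collision-free solution of Newton's equations. The scales satisfy $s_l\ge W_0(1+c\varepsilon)^l$, so the total physical time is
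$$t^*\le C\sum_l s_l^{-0.9}<\infty .$$

Also $D_{\rm ph}\to\infty$, while the spectators and the barycentre of the quartet stay bounded. The binary shrinks to a point. Up to a vanishing error, the messenger stays between the binary and the mirror, and it visits both on every trip. This gives the limits stated in the theorem.

### 7.3. Dimension

We first show that $\dim_H\Sigma\ge1$. Take two points of $\Sigma$ whose branches share $\mathcal D_0,\dots,\mathcal D_l$ and then choose indices differing by $\Delta n\ne0$. For $0\le b\le l$, let $f_b$ be the distance (3.2) between the two orbits in $\mathcal D_b$. Let $\chi_b$ and $\Gamma''_b$ be the quantities $\chi$ and $\Gamma''$ for their trips from $\mathcal D_b$.

Proposition 7(a),(c) gives $|\Delta n|\le C\varepsilon^3\chi_lf_l+C\varepsilon$. Hence
$$\Gamma''_l\le1\le|\Delta n|\le\chi_lf_l .$$

Suppose $\Gamma_b''\le\chi_bf_b$ for some $1\le b\le l$. The last term in Proposition 7(b) is then $o(f_b)$, so $f_b\le C\varepsilon|\Delta\theta|$, with the phases taken in $\mathcal D_b$. Apply Proposition 7(c) to the preceding trips, which have equal indices. This gives
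$$\Gamma''_{b-1}\le Cf_b\le C\varepsilon^4\chi_{b-1}f_{b-1}+C\varepsilon\,\Gamma''_{b-1}.$$
So both $\Gamma''_{b-1}$ and $f_b$ are at most $\chi_{b-1}f_{b-1}$. Downward induction yields
$$f_0\ge\frac{|\Delta n|}{\chi_0\chi_1\cdots\chi_l}. \tag{7.2}$$

Assign the interval $[0,1]$ to $\mathcal D_0$. Divide the interval of each disc equally among its children, in the order of their indices. This defines a surjection $\Pi:\Sigma\to[0,1]$. For our two points, Proposition 9 and (7.2) give
$$|\Delta\Pi|\le\frac{2|\Delta n|}{\prod_{b\le l}\varepsilon^5\chi_b}\le2\varepsilon^{-5(l+1)}f_0,\qquad\qquad|\Delta\Pi|\le\prod_{b<l}(\varepsilon^5\chi_b)^{-1}.$$

Since $\chi_b\ge W_0^2(1+c\varepsilon)^{2b}$, the last product decays faster than any exponential in $l$, uniformly over branches. So for every $\lambda>0$ there is $C_\lambda$ with $|\Delta\Pi|^{1+\lambda}\le C_\lambda f_0$. Thus $\Pi$ is Hölder continuous of every exponent less than one, and it is onto $[0,1]$. Hence $\dim_H\Sigma\ge1$.

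This holds in every initial disc. Applying (Slicing) in the chart of §7.1 gives dimension at least $(4N-9)+1+1=4N-7$ on the level.

Finally, by Galilean invariance the same bound holds for all positions and velocities of the barycentre, all $h$, and all $J\ne0$. Applying (Slicing) to these six functions gives dimension at least $4N-1$ in the full phase space. ∎
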